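\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\br}{\mathbf r}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
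\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Maximally approximable manifolds:\\ rigidity and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fishman, Kleinbock, Merrill and Simmons bounded the rate of intrinsic rational approximation on a nondegenerate $k$-dimensional submanifold of $\R^d$ by an explicit exponent $c(k,d)$, and asked for which pairs $(k,d)$ the bound is attained. We answer this question outside an explicit finite set of pairs, and its almost everywhere version for all pairs. The main step shows that a smooth manifold attaining the bound contains an open piece of an algebraic variety with a large group of symmetries.
\end{abstract}

\section{Introduction}

By Dirichlet's theorem, every $x\in\R^d$ is within $q^{-1-1/d}$ of a fraction $\mathbf p/q$ for infinitely many $q$. If $x$ lies on a submanifold $M$ and the fractions must lie on $M$ too, one speaks of \emph{intrinsic} approximation, and the best rate depends heavily on $M$. The right exponent is $1$ on spheres \cite{KMe}, and more generally on nonsingular rational quadrics with a rational point \cite{FKMS2}.

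For general $M$ there is no lower bound, but Fishman, Kleinbock, Merrill and Simmons \cite{FKMS} found a universal upper bound. Their simplex lemma gives an explicit number $c(k,d)$ such that no nondegenerate $k$-dimensional submanifold of $\R^d$ satisfies Dirichlet's theorem with a larger exponent. They call $M$ \emph{maximally approximable} if it satisfies Dirichlet's theorem with the exponent $c(k,d)$ itself. After \cite[Definition~1.4]{FKMS} they ask for which $(k,d)$ such a manifold exists. Their examples, quadrics and Veronese varieties, leave open already the case of surfaces in $\R^4$. The theory has since been developed on flag varieties by de Saxc\'e \cite{dS1,dS2}, but as far as we know no pair $(k,d)$ has been ruled out.

We show here that equality in the simplex lemma is rigid. Applying the lemma to forms of all degrees, we find that $M$ is locally algebraic and that a diagonal orbit attached to its osculating spaces is recurrent. Since the equations of $M$ have integer coefficients, recurrence forces the diagonal group to preserve the variety, up to conjugation. The possible dimensions then come from representation theory.

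The results are stated in \S\ref{sec:results}. Rigidity is proved in \S\ref{sec:rigid} and applied in \S\ref{sec:appl}. Some questions that we could not settle are collected in \S\ref{sec:open}.

\section{Setting and main results}\label{sec:results}

Let $M$ be a $C^\infty$ submanifold of $\R^d$ of dimension $k\geq1$. A point of $M$ is \emph{nondegenerate} if the partial derivatives of positive order of a local parametrization span $\R^d$ there. This is an open condition, and $M$ is called nondegenerate if it has such a point. (All our examples are nondegenerate everywhere.) The \emph{height} $H(r)$ of $r\in\Q^d$ is the least common denominator of its coordinates. Put
\[
N_{k,d}=\sum_{j\geq0}\max\Big(0,\,d+1-\binom{k+j}{k}\Big),\qquad
c(k,d)=\frac{d+1}{N_{k,d}},\qquad \sigma=\frac1{c(k,d)}.
\]
Thus $N_{k,d}$ is the sum of the degrees of the first $d+1$ monomials in $k$ variables. For $d\leq k(k+3)/2$ one has $\sigma=(2d-k)/(d+1)$.

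We call $x\in M$ a \emph{Dirichlet point} if there are $C_x>0$ and $r_i\in M\cap\Q^d$ with
\begin{equation}\label{dir}
r_i\to x\qquad\text{and}\qquad \|x-r_i\|\leq C_xH(r_i)^{-c(k,d)}.
\end{equation}
Let $\beta(x)$ be the supremum of the exponents that can replace $c(k,d)$ in \eqref{dir}. By \cite[Theorem~1.5]{FKMS}, $\beta(x)\leq c(k,d)$ at almost every nondegenerate point. A nondegenerate $M$ is \emph{maximally approximable} if all its points are Dirichlet points. We call it \emph{generically maximal} if it has the weaker property that $\beta(x)\geq c(k,d)$ almost everywhere. These conditions are local and invariant under rational projective transformations, so we regard $M$ as a subset of $\PP^d(\R)$ when convenient.

Our first theorem answers the question of \cite{FKMS} outside the finite set $\mathcal E$ formed by the pairs
\[
(7,11),\quad(15,33),\quad (2q,3q+2)\ \ (5\leq q\leq16,\ q\neq8),\quad
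\big(3a,\tfrac{a(3a+5)}2\big)\ \ (3\leq a<10^5).
\]

\begin{theorem}[Maximally approximable manifolds]\label{every}
There is a maximally approximable $k$-dimensional submanifold of $\R^d$ in each of the following cases:
\begin{enumerate}
\item[(i)] $d+1=\binom{k+n}{k}$ with $n\geq1$ (Veronese varieties);
\item[(ii)] $d=k+1$ (quadrics);
\item[(iii)] $(k,d+1)=(A+B-2,\,AB)$ with $A\geq B\geq2$ (Segre varieties);
\item[(iv)] $(k,d+1)=\big(2A-4,\binom A2\big)$ with $A\geq5$ (Grassmannians of planes);
\item[(v)] $(k,d)=(10,15)$ or $(16,26)$ (the spinor tenfold and the Cayley plane).
\end{enumerate}
Conversely, if there is one, then $(k,d)$ is in this list or in $\mathcal E$.
\end{theorem}

Cases (i) and (ii) are from \cite[\S2]{FKMS}. The answer is complete for $k\leq6$. For instance, $\R^d$ contains a maximally approximable surface exactly when $d=3$ or $d=n(n+3)/2$, so $\R^4$ contains none. For almost every point there is no exceptional set.

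\begin{theorem}[Generically maximal manifolds]\label{generic}
The following are equivalent:
\begin{enumerate}
\item[(a)] some $k$-dimensional submanifold of $\R^d$ is generically maximal;
\item[(b)] on some nondegenerate $k$-dimensional submanifold of $\R^d$, almost every point is a Dirichlet point;
\item[(c)] $(k,d)$ is as in (i), (iii) or (iv) above, or $(k,d+1)$ has one of the forms
\begin{gather}
\Big(q(A-1),\ A+q\tbinom A2\Big),\qquad A\geq2,\ q\geq1,\label{famH}\\
\Big(A+B-2+j\tbinom{A-1}{p},\ AB+j\tbinom A{p+1}\Big),\qquad A=pB,\ \ p,B\geq2,\ \ j\geq1.\label{famS}
\end{gather}
\end{enumerate}
\end{theorem}

The families \eqref{famH} and \eqref{famS} contain the pairs in (ii) and (v). Both theorems rest on the following converse to the Dirichlet theorems for quadrics and Veronese varieties.

\begin{theorem}[Rigidity]\label{rigid}
Let $M$ be generically maximal. Every nonempty open set of nondegenerate points of $M$ contains an open piece of a variety $X$ which, after a rational projective transformation, is the closure of the graph of a map $\R^k\to\R^{d-k}$ given by homogeneous polynomials with rational coefficients. If $d=k+1$, then $X$ is a quadric. If $d\geq k(k+3)/2$, then $X$ is a Veronese variety.
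\end{theorem}

\section{The simplex lemma, diagonal flows and rigidity}\label{sec:rigid}

In this section $M$ is generically maximal, and after shrinking it we assume that all its points are nondegenerate. Let $f:U\to M$ be a parametrization, put $V=\R^{d+1}$ and $F=(1,f):U\to V$, and identify $x\in U$ with $f(x)$.

\subsection{Forms of arbitrary degree}

For a space $\cP$ of forms of degree $m$ on $V$, put
\[
N_x(\cP)=\sum_{j\geq1}\dim\{P\in\cP:\ \ord_x(P\circ F)\geq j\}.
\]
This is upper semicontinuous in $x$. When finite, it is the sum of the orders of an \emph{adapted} basis of $\cP$, that is, a basis whose initial Taylor forms at $x$ are linearly independent.

For the space of all linear forms, the next lemma is in essence \cite[Lemma~4.1 and Theorem~1.5]{FKMS}. The use of higher degrees goes back to Bombieri and Pila \cite{BP}, and the measure argument follows \cite{PV}. Average orders of vanishing play a similar role for algebraic points in \cite{MR}.

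\begin{lemma}[Simplex lemma in degree $m$]\label{simplex}
If $\cP$ is defined over $\Q$, then $N_x(\cP)\leq m\sigma\dim\cP$ on a dense open subset of $\{x:N_x(\cP)<\infty\}$.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_h$ be a basis with integer coefficients. If the lemma fails, there are integers $N>m\sigma h$ and $D\geq1$ and a closed ball $\cB$ on which $N_x(\cP)\geq N$ and every nonzero $P\in\cP$ has order at most $D$.

Using an adapted basis, we see that the smooth function $\det\big(P_i(F(x_l))\big)$ of $(x_1,\dots,x_h)$ vanishes to order $N$ at $(x,\dots,x)$ for all $x\in\cB$. So it is $O(\rho^N)$, uniformly, when all $x_l\in B(x,2\rho)$. If the $f(x_l)$ are rational of height at most $Q$, it is either zero or at least $Q^{-mh}$ in absolute value.

Choose $\tau$ and $\eps\in(0,1)$ with $mh/N<\tau<(1+\eps)\tau<c(k,d)$, and put $\rho=Q^{-\tau}$. For large $Q$ these determinants vanish. Hence some $P\in\cP$ of norm one vanishes at all rational points of height at most $Q$ in $B(x,2\rho)$. The Taylor polynomial of degree $D$ of $z\mapsto P(F(x+\rho z))$ has norm $\gg\rho^D$, and the remainder and its gradient are $O(\rho^{D+1})$. After normalization this polynomial is therefore $O(\rho^\eps)$ within distance $\rho^\eps$ of a zero of the function. By the Remez inequality, that happens on a subset of the unit ball of measure $O(\rho^{\eps/D})$.

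Covering $\cB$ by $O(\rho^{-k})$ balls of radius $\rho$, we find that the points within $Q^{-(1+\eps)\tau}$ of a rational point of $M$ of height at most $Q$ have measure $O(\rho^{\eps/D})$. The Borel--Cantelli lemma along $Q=2^l$ gives $\beta\leq(1+\eps)\tau$ almost everywhere on $\cB$, a contradiction.
\end{proof}

\begin{lemma}[Algebraicity]\label{alg}
Some nonempty open subset of $M$ is open in the set of smooth real points of a geometrically irreducible $\Q$-variety $X\subset\PP^d$ of dimension $k$, which lies in no hyperplane.
\end{lemma}

\begin{proof}
Let $\Sigma_m(x)\subset\Sym^mV$ be the span of the derivatives of all orders $\geq0$ of $F^m$ at $x$. Its annihilator $I_m(x)$ consists of the forms $P$ such that $P\circ F$ is flat at $x$. The dimension of $\Sigma_m(x)$ is bounded and lower semicontinuous, hence locally constant on a dense open set $U_m$. There $\Sigma_m$ is a smooth bundle stable under differentiation, so it is locally constant. Thus for $x\in U_m$ the forms in $I_m(x)$ vanish on a neighbourhood of $x$.

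By Baire's theorem there is $x_0\in\bigcap U_m$. The ideal $I=\bigoplus I_m(x_0)$ is prime over $\C$, because formal power series form a domain. Let $X$ be its zero set. As $I$ is finitely generated, $X$ contains a neighbourhood of $x_0$ in $M$, and $I$ is the ideal of that neighbourhood. Rational points are dense in $M$, so $X$ is defined over $\Q$. Nondegeneracy gives $I_1=0$.

Let $\cP$ be a complement of $I_m$ spanned by monomials, and let $h=\dim\cP$. At most $\binom{k+j}k$ members of an adapted basis have order $\leq j$, so $N_x(\cP)\gg_k h^{1+1/k}$. Lemma~\ref{simplex} now gives $h\ll m^k$ for all $m$, whence $\dim X=k$. It remains to remove the singular locus, which has smaller dimension.
\end{proof}

We replace $M$ by such an open piece and take $f$ analytic. Every nonempty open subset of $M$ is then Zariski dense in $X$.

\subsection{Recurrence}

For a smooth point $x\in X(\C)$, let $O_j(x)\subset V_\C$ be the span of the derivatives of order $\leq j$ of a local lift of $X$. Then $\dim O_j(x)\leq\min\big(d+1,\binom{k+j}k\big)$ and $N_x(V^*)=\sum_j(d+1-\dim O_j(x))$. Lemma~\ref{simplex} gives $N_x(V^*)\leq N_{k,d}$ at some point. So all these dimensions attain their upper bounds on a nonempty Zariski open set $X^\circ$, which we may assume contains $M$. Define $n\geq1$ by
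\[
\binom{k+n}k\leq d+1<\binom{k+n+1}k .
\]
Fix an orthogonal decomposition $V=\tilde V_0\oplus\dots\oplus\tilde V_{n+1}$ and, shrinking $U$, an analytic map $u:U\to\SL(V)$ with $u(x)O_j(x)=\tilde V_0\oplus\dots\oplus\tilde V_j$. Let $\tilde a_t$ act on $\tilde V_j$ by $e^{(j-\sigma)t}$. It has determinant one by the definition of $\sigma$.

\begin{lemma}[Recurrence]\label{rec}
For $x$ in a set of positive measure in any nonempty open subset of $U$, there are $t_i\to\infty$, a bounded sequence $b_i\in\SL(V)$ and $\gamma_i\in\SL_{d+1}(\Z)$ such that $\tilde a_{t_i}u(x)=b_i\gamma_i$.
\end{lemma}

\begin{proof}
We use submodularity and Galois descent, as in \cite{BS}. For a subspace $W\subset V_\C$ and $x\in X^\circ$, put
\[
\phi_x(W)=\sum_j(j-\sigma)\dim\frac{W\cap O_j(x)}{W\cap O_{j-1}(x)}
=(n+1-\sigma)\dim W-\sum_{j=0}^n\dim(W\cap O_j(x)).
\]
The maximum $\phi(W)$ over $x$ is attained on a Zariski open set. Hence
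\[
\phi(W+W')+\phi(W\cap W')\leq\phi(W)+\phi(W'),
\]
and there is a largest subspace $W$ minimizing $\phi$. It is rational, because $\phi$ is invariant under $\mathrm{Aut}(\C)$. Counting dimensions gives $N_x(W^\perp)=\sigma\dim W^\perp-\phi_x(W)$, so $\phi(W)\geq0$ by Lemma~\ref{simplex}. Thus $\phi\geq0$ on all subspaces.

By Mahler's criterion and the nondivergence theorem of Kleinbock and Margulis \cite[Proposition~3.4 and Theorem~5.2]{KM}, every point of $U$ lies in an arbitrarily small ball $\cB$ with the following property. For each $\rho>0$ there is a compact set $\mathcal K$ of lattices such that, if $g\in\SL(V)$ satisfies $\sup_{x\in\cB}\|gu(x)\bw\|\geq\rho$ for all nonzero decomposable integer multivectors $\bw$, then $gu(x)\Z^{d+1}\in\mathcal K$ on at least half of $\cB$.

If $\bw$ represents a real subspace $W$, the largest weight of $\tilde a_t$ occurring in $u(x)\bw$ is $\phi_x(W)$. So the projection of $u(x)\bw$ to the nonnegative weight spaces does not vanish identically on $\cB$. By compactness of the Grassmannians, a single $\rho$ serves for all $g=\tilde a_t$ with $t\geq0$. The points $x$ with $\tilde a_tu(x)\Z^{d+1}\in\mathcal K$ for infinitely many $t\in\N$ then fill at least half of $\cB$.
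\end{proof}

\subsection{Symmetries}

Let $G$ be the identity component of the stabilizer of $X$ in $\SL(V)$. It is a $\Q$-group, with Lie algebra $\fg$. The next proposition shows in particular that $X$ is Euler-symmetric in the sense of Fu and Hwang \cite{FH}, whose description of such varieties is reflected in part (a).

The proof plays the integrality of the equations against a diagonal flow, as Kleinbock and de Saxc\'e do for quadrics in \cite[Lemma~3.1]{KS}. There the flow is known to preserve the variety, while here this has to be proved.

\begin{proposition}[Structure of $X$]\label{structure}
There are a rational point $o=[v_0]\in M$, a decomposition $V=V_0\oplus\dots\oplus V_{n+1}$ with $V_0=\R v_0$, and $E\in\fg(\Q)$ acting on $V_j$ by $j-\sigma$, with the following properties. Write $\fg_j$ for the $j$-eigenspace of $\operatorname{ad}E$.
\begin{enumerate}
\item[(a)] One has $\fg_j=0$ for $j\geq2$, the algebra $\fn=\fg_1$ is abelian of dimension $k$, and $X$ is the closure of $\exp(\fn)o$. The map $\Sym^j\fn\to V_j$ given by acting on $v_0$ is onto for all $j$, and bijective for $j\leq n$.
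\item[(b)] The trace of $E$ on every $G$-invariant subspace of $V_\C$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: $X$ is equivalent to its limit under the flow.}
Fix $m$ such that $I_m$ cuts out $X$. Let $\cP$ be a rational complement of $I_m$, of dimension $h$, and let $\bw\in\bigwedge^h\Sym^m\Z^{d+1}$ represent the annihilator of $I_m$. The vector $\bw$ determines $X$. By Lemmas~\ref{simplex} and~\ref{rec}, a set of positive measure of points $x$ satisfy both $N_x(\cP)\leq m\sigma h$ and the conclusion of Lemma~\ref{rec}. Fix one. By Taylor's formula,
\begin{equation}\label{limit}
e^{\sigma t}\tilde a_tu(x)F(x+e^{-t}z)\longrightarrow\Phi(z)=\sum_j\Phi_j(z)\qquad(t\to\infty),
\end{equation}
where $\Phi_j$ is a homogeneous polynomial map of degree $j$ whose values span $\tilde V_j$.

Choose $z_1,\dots,z_h$ at which the initial forms of an adapted basis of $\cP$ have nonzero determinant. Then $\bigwedge_lF(x+e^{-t}z_l)^m=\Delta(t)\bw$ with $|\Delta(t)|\asymp e^{-N_x(\cP)t}$. By \eqref{limit},
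\[
\|\tilde a_tu(x)\bw\|\ll e^{(N_x(\cP)-m\sigma h)t}\leq1 .
\]
So the integer vectors $\gamma_i\bw$ are bounded. Passing to a subsequence, we may assume that they are all equal and that $b_i\to b$. Then $\gamma_iX=\gamma_1X$, and \eqref{limit} shows that $b\gamma_1X$ contains the closure $X_0$ of $[\Phi(\C^k)]$. Both are irreducible of dimension $k$, so $b\gamma_1X=X_0$.

\emph{Step 2: proof of (a).}
The coordinates of $\Phi$ span a space of polynomials of degree $\leq n+1$ containing all those of degree $\leq n$. Such a space is invariant under translations. Translations therefore act linearly on $X_0$ with an open orbit, and $\tilde a_t$ preserves $X_0$ as well.

It follows that $G$ has an open orbit $\Omega\subset X^\circ$, and that every $y\in\Omega$ has an \emph{Euler element}: an element of $\fg$ preserving each $O_j(y)$ and acting on $O_j(y)/O_{j-1}(y)$ by $j-\sigma$. These are affine linear conditions, so there is an Euler element over any field of definition of $y$. Take a rational point $o\in M\cap\Omega$ and a rational Euler element $E$ at $o$, with eigenspaces $V_j$.

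Since the orbit of $o$ is open, $\fg_1v_0=V_1$, and $\fg_jv_0=0$ for $j\geq2$. Near $o$ the variety $X$ is a graph over $V_1$, and $e^{tE}$ acts on this chart as multiplication by $e^t$. An element $\xi\in\fg_j$ induces a vector field whose coefficients are homogeneous of degree $1-j$. If $j\geq1$ and $\xi v_0=0$, this field vanishes. Then every point of $X$ is an eigenline of the nilpotent map $\xi$, so $\xi=0$.

Hence $\fg_j=0$ for $j\geq2$, and $\fn\simeq V_1$ is abelian with an open orbit through $o$. Since $X$ spans $V$, we get $V_j=\fn^jv_0$. Bijectivity for $j\leq n$ follows by comparing dimensions.

\emph{Step 3: proof of (b).}
Let $W$ be $G$-invariant. Then $\phi_y(W)$ is constant on $\Omega$, so every Euler element has trace $\phi(W)$ on $W$, and the same trace on the Galois conjugates of $W$. Let $\chi$ be the product of the $l$ distinct conjugates of the character $\det(\cdot|_W)$. This is a $\Q$-character of $G$, so $|\chi|=1$ on $G(\Z)$.

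Repeat Step 1 with $x\in\Omega$, and let $E_x$ be a real Euler element at $x$. Passing to a further subsequence, we may assume that $\delta_i=\gamma_1^{-1}\gamma_i$ lies in $G(\Z)$. The norm of $\tilde a_tu(x)$ on $O_j(x)$ is $O(e^{(j-\sigma)t})$, so $\tilde a_tu(x)e^{-tE_x}$ is bounded for $t\geq0$. Hence $\delta_ie^{-t_iE_x}$ is bounded in $G(\R)$. Applying $\chi$, we see that $e^{-t_il\phi(W)}$ is bounded above and below, so $\phi(W)=0$.
\end{proof}

\section{Applications to maximal approximability}\label{sec:appl}

\subsection{The possible varieties}\label{sec:list}

Keep the notation of Proposition~\ref{structure}, put $a_t=e^{tE}$, and call $j$ the \emph{level} of $V_j$. Choose a Levi decomposition $\fg=\mathfrak l\oplus\fr$ over $\Q$ with $E\in\mathfrak l$, where $\fr$ is the Lie algebra of the unipotent radical. The irreducible $\mathfrak l$-submodules of $V_\C$ are the composition factors for $G$. By (b), the central component of $E$ vanishes on each of them, so it is zero.

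The ideal $\fs\subset\mathfrak l$ generated by $E$ is therefore semisimple. We have $\fs=\fs_{-1}\oplus\fs_0\oplus\fs_1$ and $\fn=\fs_1\oplus\fr_1$. The line $V_0$ is stable under the parabolic subalgebra $\fs_{-1}\oplus\fs_0$, so it generates an absolutely irreducible $\fs$-module $V^0$. Put $W=\fr V$, a proper subspace of $V$. Since $v_0$ generates $V$ under $\fn$,
\[
V=V^0\oplus W,\qquad W_1=\fr_1v_0\simeq\fr_1,
\]
and $W=0$ if $\fr_1=0$.

In the rest of this subsection we work over $\C$, choose positive roots in $\fs_0\oplus\fs_1$, and use the tables of \cite{Bou}. The orbit $Y\subset\PP(V^0)$ of $o$ is a product of irreducible compact Hermitian symmetric spaces, of ranks $\rho_i$ say. The highest weight of $(V^0)^*$ is $\lambda=\sum m_i\varpi_{\alpha_i}$, where the $\alpha_i$ are the simple roots in $\fs_1$, and $\lambda(E)=\sigma$.

The top level of $V^0$ is $\sum m_i\rho_i$. The $(m_i+1)$-th power of the root vector of $\alpha_i$ kills $v_0$. So (a) gives
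\begin{equation}\label{ranks}
m_i\geq n,\qquad\sum m_i\rho_i\leq n+1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{rigid}]
The first assertion is Proposition~\ref{structure}(a). If $d=k+1$, the graph is given by one quadratic form. Suppose that $d\geq k(k+3)/2$, that is, $n\geq2$. By \eqref{ranks} we may assume that $\fs=\fsl_A$, $E=\varpi_1^\vee$ and $\lambda=m\varpi_1$ with $m\leq n+1$. It suffices to show that $\fr_1=0$.

Identify $V^*$ with a space of polynomials on $\fn$ through $z\mapsto\exp(z)v_0$. Then $\fn$ acts by constant vector fields, and $\fs_0$ by linear vector fields plus the character $\lambda$. If $\fr_1\neq0$, choose a linear form on $\fn$ that vanishes on $\fs_1$ and is a highest weight vector for $\fs_0$. Its weight $\psi=\sum c_i\varpi_i$ satisfies $\psi(E)=-1$.

The $n$-th power of this form lies in $V^*$ and is a highest weight vector for $\fs$, so $\lambda+n\psi$ is dominant. Hence $c_i\geq0$ for $i\geq2$, and the integer $c_1$ is at least $-m/n>-2$. But then $\psi(E)\geq-\varpi_1(E)=-(A-1)/A>-1$, a contradiction.
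\end{proof}

The cases $n\geq2$ and $d\leq k+1$ give pairs as in (i) or (ii). Assume from now on that $n=1$ and $d\geq k+2$, so that $1<\sigma<2$. Projective spaces and quadrics have $\lambda(E)\leq1$. So \eqref{ranks} leaves only the possibilities in the first three columns of this table.
\begin{equation}\label{table}
\begin{array}{l|c|c|l}
\fs&V^0&\sigma&\text{summands of }W\\\hline
\fsl_A,\ A\geq3&\Sym^2\C^A&2-\frac2A&\bigwedge^2\C^A\\[2pt]
\fsl_A\oplus\fsl_B,\ A\geq B\geq2,\ A\geq3&\C^A\otimes\C^B&2-\frac1A-\frac1B&\bigwedge^{p+1}\C^A\ \text{ if }A=pB\\[2pt]
\fsl_A,\ A\geq5&\bigwedge^2\C^A&2-\frac4A&(\C^6)^*\ \text{ if }A=6\\[2pt]
\mathfrak{so}_{10}&\C^{16}&5/4&\text{none}\\
\mathfrak e_6&\C^{27}&4/3&\text{none}
\end{array}
\end{equation}

\begin{lemma}\label{summands}
Every irreducible $\fs$-summand of $W$ appears in the last column. If $A=B$ in the second row, it may belong to either factor.
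\end{lemma}

\begin{proof}
A summand has levels in $\{1,2\}$, and both occur because $E$ has trace zero on it. So the highest weight $\lambda'$ of its dual satisfies
\[
\lambda'(E)=\sigma-1,\qquad(\lambda'-w_0\lambda')(E)=1,
\]
where $w_0$ is the longest element of the Weyl group. The second expression is additive in $\lambda'$ and is a positive integer on each fundamental weight. Hence $\lambda'$ is a fundamental weight $\varpi_i$.

In the first two rows, $\varpi_i(E)=1-i/A$ on the factor $\fsl_A$, which gives $i=2$ and $i=1+A/B$ respectively. The factor $\fsl_B$ would need $i=1+B/A$, so $A=B$. In the third row the second equation forces $i\in\{1,A-1\}$. Then $\varpi_i(E)$ is $1-2/A$ or $2/A$, and the first equation gives $A=6$, $i=5$. In the last two rows all $\varpi_i(E)$ are at least $1/2$ and $2/3$ respectively, which exceeds $\sigma-1$.
\end{proof}

Since $E$ has trace zero on $W$, we have $k=\dim Y+(2-\sigma)\dim W$. Suppose that $W$ has $j\geq1$ summands. The first row gives \eqref{famH} with $q=1+j$. The second gives \eqref{famH} with $q=2+j$ if $p=1$, and \eqref{famS} if $p\geq2$. The third gives \eqref{famH} with $A=3$ and $q=4+2j$. If $W=0$, the pair is listed in Theorem~\ref{every}. This proves that (a) implies (c) in Theorem~\ref{generic}.

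\subsection{Dirichlet theorems}

For Grassmannians, de Saxc\'e \cite{dS2} proved Dirichlet's principle with the optimal exponent, and products of projective lines are treated in \cite{FS}. We need further varieties and no loss of $\eps$ in the exponent, so we give a uniform proof. Its idea, following the square of the distance into the cusp along a diagonal orbit, is close to that of \cite{dS2}. The function $\Psi$ below is a version of the squared norm of Grayson's polygon \cite{Gr}.

\begin{proposition}[Every point]\label{dirichlet}
Let $Y\subset\PP(V^0)$ be the split $\Q$-form of one of the varieties in the last four rows of \eqref{table}. Then $Y(\R)$ is maximally approximable.
\end{proposition}

\begin{proof}
The levels $0,1,2$ of $V^0$ have dimensions $1$, $k$ and $d-k\leq\binom{k+1}2$. As $E$ has trace zero, the number $\sigma$ in the table is indeed $1/c(k,d)$.

Let $S$ be the simply connected Chevalley group, $\Gamma=S(\Z)$, and let $S(\R)=K\exp(\mathfrak a)\,\mathcal U$ be the standard Iwasawa decomposition \cite{St}. Write $h(g)\in\mathfrak a$ for the middle component of $g$. In this proof the positive roots are chosen so that $v_0$ is a highest weight vector, of weight $\lambda$. The root system is simply laced. We identify $\mathfrak a$ with its dual by the invariant form $\langle\cdot,\cdot\rangle$ for which roots have square length $2$, so that $E=-\lambda$.

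Representations carry their standard $K$-invariant scalar products $(\cdot,\cdot)$. Since $V^0$ is minuscule, it has an orthonormal basis of integer weight vectors $v_\mu$, all on the cone over $Y$.

\emph{Step 1: an energy.} Let $\mathfrak a^+$ be the closed dominant cone, and put
\[
\Psi(g)=\sup\big\{-2\langle\eta,h(g\gamma)\rangle-|\eta|^2:\ \gamma\in\Gamma,\ \eta\in\mathfrak a^+\big\}\geq0 .
\]
For a dominant weight $\varpi$, the number $\langle\varpi,h(g\gamma)\rangle$ is the logarithm of the norm of the image under $g\gamma$ of an integer highest weight vector. As $\gamma$ varies, it takes finitely many values below any bound, and it is bounded below locally uniformly in $g$. So $\eta$ may locally be confined to a compact set, and $\Psi$ is finite and locally Lipschitz.

The supremum is attained. Indeed, along a maximizing sequence we may assume that $\eta$ converges and that $\langle\varpi,h(g\gamma)\rangle$ is nondecreasing for each fundamental $\varpi$. The first $\gamma$ and the limit $\eta$ then form a maximizer.

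Fix such an $\eta$. Among the maximizing $\gamma$, choose one for which $h=h(g\gamma)$ has the least pairing with the sum of the fundamental weights. Let $J$ be the set of simple roots orthogonal to $\eta$. For $\alpha\in J$, multiplying $\gamma$ by the copy of $\SL_2(\Z)$ attached to $\alpha$ changes $h$ only by a multiple of $\alpha$. Reduction of planar lattices therefore gives $\langle\alpha,h\rangle\leq\log(2/\sqrt3)$. Optimality of $\eta$ means that $h+\eta=\sum_{\alpha\in J}c_\alpha\alpha$ with $c_\alpha\geq0$. Hence
\[
|h+\eta|^2=\sum c_\alpha\langle\alpha,h\rangle\ll|h+\eta|,
\]
and $h=-\eta+O(1)$. In particular $\langle\alpha,h\rangle$ is bounded above for all positive roots. After multiplying $\gamma$ by an element of $\mathcal U\cap\Gamma$, we obtain
\begin{equation}\label{reduced}
g\gamma=\kappa\,\upsilon\,e^h,\qquad\kappa\in K,\quad\upsilon\in\mathcal U\text{ bounded},\quad h=-\eta+O(1).
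\end{equation}

\emph{Step 2: a good vector.} Let $x=[s^{-1}v_0]$ with $s\in K$. Since $\Psi\geq0$, there are arbitrarily large $t$ at which $\Psi(a_ts)$ has a derivative that is at least $-1$. Take \eqref{reduced} for $g=a_ts$ at such a time, and write $z=\kappa^{-1}v_0=\sum z_\mu v_\mu$.

With $\gamma$ and $\eta$ fixed, the expression defining $\Psi$ is a smooth function of time that touches $\Psi$ from below, so it has the same derivative. Since $(\xi v_0,v_0)=-\langle E,\xi\rangle$ for all $\xi\in\fs$, this derivative is
\[
-2\langle\eta,\Ad(\kappa^{-1})E\rangle=2(\eta z,z)=-2\sum z_\mu^2\langle\mu,h\rangle+O(1).
\]
Now $\sum z_\mu^2=1$ and $\sum z_\mu^2\log|z_\mu|=O(1)$. So some $\mu$ satisfies $e^{\langle\mu,h\rangle}\ll|z_\mu|^4$.

The vector $v_\mu$ is a combination, with bounded coefficients, of vectors $\upsilon v_{\mu'}$ with $\mu'\geq\mu$. For these, $\langle\mu',h\rangle\leq\langle\mu,h\rangle+O(1)$. So for one of them $\theta=|(\upsilon v_{\mu'},z)|\gg|z_\mu|$. Put $\br=\gamma v_{\mu'}$ and $R=e^{\langle\mu',h\rangle}$. Then $\br$ is an integer vector on the cone over $Y$, and
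\[
\|a_ts\br\|\asymp R\ll\theta^4\ll1,\qquad|(a_ts\br,v_0)|=\theta R .
\]

\emph{Step 3: conclusion.} The component of $s\br$ along $v_0$ has size $e^{\sigma t}\theta R$, and the others are $O(e^{(\sigma-1)t}R)$. Hence
\[
\dist(x,[\br])\ll e^{-t}/\theta,\qquad 1\leq\|\br\|\ll e^{\sigma t}\theta^4.
\]
As $\sigma<2$, the second estimate gives $\theta\gg e^{-t/2}$, so $[\br]\to x$. Finally, $\|\br\|\dist(x,[\br])^\sigma\ll\theta^{4-\sigma}\ll1$.
\end{proof}

This proves the existence part of Theorem~\ref{every}. Since (b) clearly implies (a) in Theorem~\ref{generic}, the next proposition completes the proof of that theorem.

\begin{proposition}[Almost every point]
For each pair \eqref{famH} or \eqref{famS} there is a nondegenerate manifold almost all of whose points are Dirichlet points.
\end{proposition}

\begin{proof}
For \eqref{famH} take $S=\SL_A$, $V^0=\Sym^2\R^A$ and $W=(\bigwedge^2\R^A)^{q-1}$. For \eqref{famS} take $S=\SL_A\times\SL_B$, $V^0=\R^A\otimes\R^B$ and $W=(\bigwedge^{p+1}\R^A)^j$. With $E$, $\sigma$ and $v_0$ as in the first two rows of \eqref{table}, let $M=S(\R)[v_0+W_1]$.

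This is a vector bundle over $Y(\R)$ of dimension $k$. It is analytic and connected and spans $V^0\oplus W$, so it is nondegenerate. Level two is a quotient of $\Sym^2\fs_1\oplus(\fs_1\otimes W_1)$, so as before $\sigma=1/c(k,d)$.

By Poincar\'e recurrence, for almost every $s\in S(\R)$ there are $t_i\to\infty$ and $\gamma_i\in S(\Z)$ with $a_{t_i}s\gamma_i\to s$. It suffices to show that for such $s$, every $x=[s^{-1}(v_0+\omega)]$ with $\omega\in W_1$ is a Dirichlet point.

Fix $s_0\in S(\Q)$ close to $s^{-1}$, so that $b=a_{t}s\gamma_is_0$ is close to the identity for large $t=t_i$. Let $\tau v_0$ be the level zero component of $bv_0$. Choose an integer vector $w\in W_1$ such that the level one component of $bw$ is $e^t\tau\omega+O(1)$. The vectors $\br=\gamma_is_0(v_0+w)$ have bounded denominators, $[\br]\in M$, and
\[
s\br=a_{-t}b(v_0+w)=e^{\sigma t}\big(\tau(v_0+\omega)+O(e^{-t})\big).
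\]
So $\|\br\|\ll e^{\sigma t}$ and $\dist(x,[\br])\ll e^{-t}$.
\end{proof}

\subsection{Points that are not Dirichlet points}\label{sec:bad}

We turn to the converse in Theorem~\ref{every}. Let $M$ be maximally approximable. By \S\ref{sec:list} we may assume that we are in one of the first three rows of \eqref{table}, with $W\neq0$. Since $E$ is rational, the description of the forms of $\fsl_A$ by simple algebras leaves two possibilities over $\Q$.
\begin{enumerate}
\item[(H)] The pair is \eqref{famH} with $A\geq3$, and $\fs=\fsl_A(\mathcal C)$. Here $\mathcal C$ is $\Q$, a quadratic \'etale algebra, or (only if $A=3$) a quaternion algebra. The space $V^0$ consists of the Hermitian matrices over $\mathcal C$, and $Y$ of those of rank one. We put $\delta=\dim\mathcal C$, $p=1$ and $\fs'=\fsl_A(\Q)$.
\item[(S)] The pair is \eqref{famS}, and $\fs=\fs'=\fsl_A(\Q)\oplus\fsl_B(\Q)$.
\end{enumerate}
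In both cases we may assume that $E\in\fs'$, with component $\diag(1-A,1,\dots,1)/A$ in $\fsl_A$. As an $\fs'$-module, $W=\bigwedge^{p+1}\R^A\otimes\cN$, where $\dim\cN=q-\delta$ in case (H) and $\dim\cN=j$ in case (S).

Let $\overline W$ be the quotient of $W$ by the $\fs$-module generated by $\fr_1\fr_1v_0$. As an $\fs'$-module it is a sum of $\nu$ copies of $\bigwedge^{p+1}\R^A$, for some $\nu$.

\begin{lemma}\label{layers}
One has $\dim\cN=\nu$ in case (S), and in case (H) if $\delta=4$ or if $\delta=2$ and $A\geq4$. In case (H) one always has $\dim\cN\leq\nu+\binom\nu2+\binom\nu3$.
\end{lemma}

\begin{proof}
The centre of the simply connected complex group of $\fs$ acts on $V^0$ by a character $\chi_0$. On $\fr_1\fr_1v_0\subset W$ it acts by characters $\chi'\chi''/\chi_0$, where $\chi'$ and $\chi''$ occur in $W$. In case (S) the centre of $\SL_B$ acts trivially on $W$ but not on $V^0$. For $\delta=4$ we have $\chi_0=z^2$ and $\chi'=z^{-1}$ on sixth roots of unity. For $\delta=2$ we have $\chi_0=z_1z_2$ and $\chi'\in\{z_1^2,z_2^2\}$ on pairs of $A$-th roots of unity. In the cases of the first assertion no $\chi'\chi''/\chi_0$ occurs in $W$, so $\fr_1\fr_1v_0=0$.

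In case (H), for $\xi\in\fr_1$ write $\xi v_0=\sum_{i\geq2}e_1\wedge e_i\otimes x_i$. Equivariance under $\fsl_{A-1}$ shows that
\[
\tfrac12\xi^2v_0=\sum_{2\leq i<l}e_i\wedge e_l\otimes x_ix_l
\]
for an anticommutative product on $\cN$, and that $\nu=\dim\cN/\cN^2$. For $v=(1,v_2,\dots,v_A)$, the points of the cone over $X$ lying above $v^2\in V^0$ are then the vectors $v^2+\sum_{i<l}e_i\wedge e_l\otimes w_{il}$ with
\[
w_{il}=v_iw_{1l}-v_lw_{1i}+w_{1i}w_{1l}\qquad(2\leq i<l).
\]
Take $v=e_1+e_2$, $w_{12}=x$ and $w_{13}=y$, so that $w_{23}=y+xy$. The exchange of $e_1$ and $e_2$ preserves $X$, being proportional to an element of $\SL_A(\C)$. It gives $y=w_{23}-xw_{23}$, that is, $x(xy)=0$.

By polarization, $x(yz)$ and $x(y(zw))$ are alternating. Hence
\[
(xy)(zw)=z(w(xy))=x(y(zw))=(zw)(xy),
\]
and by anticommutativity all products of four elements vanish. So $\cN$ is spanned by $\nu$ generators and their alternating double and triple products.
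\end{proof}

Project $X$ to $\PP(V^0\oplus\overline W)$. This rational linear map is defined near $o$, and it increases heights and distances by at most a constant factor. It maps a neighbourhood of $o$ onto the set of points $[\exp(y)(v_0+\omega)]$ with small $y\in\fs_1$ and $\omega\in\overline W_1$.

Fix a small $y$ and put $s=\exp(y)$. For a rational approximation of height $H$ as in \eqref{dir}, choose $t\in\N$ with $e^{\sigma t}\asymp H$. We see that for almost every small $\omega$, there are infinitely many $t$ and integer vectors $\bv\in V^0$, $\bw\in\overline W$ with
\begin{equation}\label{event}
\begin{gathered}
a_ts^{-1}\bv=\tau\exp(z)v_0,\qquad a_ts^{-1}\bw=\tau\exp(z)\,e^t\omega',\\
|\tau|\asymp1,\qquad z\in\fs_1,\ \|z\|\ll1,\qquad\omega'\in\overline W_1,\ \|\omega'-\omega\|\ll e^{-t}.
\end{gathered}
\end{equation}
The implied constants depend on $\omega$, but may be taken from a countable set. Fix them, and let $m_t$ be the measure of the set of small $\omega$ for which \eqref{event} has a solution at time $t$. By the Borel--Cantelli lemma, \emph{we reach a contradiction if we find $y$ such that $\sum m_t<\infty$ for every choice of the constants.}

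\begin{lemma}\label{count}
Let $\vartheta=A-1$ in case (S). In case (H) let $\vartheta=\delta(A-1)$ if $\delta\leq2$, and $\vartheta=10$ if $\delta=4$. Then
\[
\nu\binom{A-2}{p-1}(A-1-p)\leq\vartheta .
\]
\end{lemma}

\begin{proof}
Put $\zeta=\diag(-1,\dots,-1,A-1)/(A(A-1))\in\fsl_A$ and $L=e^{t/(A(A-1))}$. Then $E-\zeta$ generates the usual flow of simultaneous approximation in $\SL_{A-1}$, or in $\SL_{A-1}\times\SL_B$ in case (S). Choose a small $y$ in the Lie algebra of this subgroup, badly approximable in each factor. By Dani's correspondence \cite{Da} its orbit is bounded. So $a_ts^{-1}=e^{t\zeta}b_t\gamma_t$, where $b_t$ is bounded, $\gamma_t$ is integral, and both commute with $\zeta$.

On $V^0$ the map $e^{t\zeta}$ expands every eigenspace except the one containing $v_0$, which we call $V^-$. There it acts by $L^{-2}$ in case (H) and by $L^{-1}$ in case (S). For large $t$, \eqref{event} thus forces $\gamma_t\bv$ to be an integer point of $V^-$ on the cone over $Y$, of norm $O(L^2)$ or $O(L)$ respectively.

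There are $O(L^{\vartheta+\eps})$ such points. For $\delta=1$ one counts the integer multiples of squares $v^2$ with $v\in\Z^{A-1}$. For $\mathcal C=\Q^2$ and in case (S) one counts the products $v\otimes v'$, using $B\leq A-1$ in case (S). For a quadratic field, the $A-1$ diagonal entries fix the norms of the others, which leaves $O(L^\eps)$ choices. For $\delta=4$ one uses the trivial bound for a quadric in six variables.

Each $\bv$ determines $\tau$ and $z$. Since $zv_0\in V^-$, the element $z$ commutes with $\zeta$. Let $\overline W^+$ be the eigenspace of $\overline W$ on which $e^{t\zeta}$ acts by $L^{A-1-p}$. Its level one part has dimension $\nu\binom{A-2}{p-1}$. By \eqref{event}, the component of $e^t\omega'$ in $\overline W^+$ lies in a lattice that depends only on $\bv$ and $t$ and has first minimum $\gg L^{A-1-p}$. As $L^{A-1-p}\leq e^t$, we get
\[
m_t\ll L^{\vartheta+\eps-\nu\binom{A-2}{p-1}(A-1-p)} .
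\]
This is summable if the stated inequality fails.
\end{proof}

Lemmas~\ref{layers} and~\ref{count} leave very few cases. In case (S) they force $A=4$ and $j=1$, which is the pair $(7,11)$. In case (H) they give the following bounds on $q$.
\[
\begin{array}{c|ccc}
&A=3&A=4&A\geq5\\\hline
\delta=1&4&2&2\\
\delta=2&16&5&4\\
\delta=4&14&&
\end{array}
\]
For $q=1,2,4$ the pair \eqref{famH} falls under (i), (iii), (iv) respectively. The cases $(A,q)=(3,3)$ and $(3,8)$ fall under (iii) and (v). Every other remaining pair is in $\mathcal E$, unless $q=3$ and $A\geq10^5$.

\subsection{The last family}

Suppose that $q=3$ and $A\geq10^5$. Then $\delta=2$, and $W=\overline W$ is absolutely irreducible. It singles out one factor of $\fs$, so $\mathcal C=\Q^2$. Thus $X$ is the closure of the set of points $[v\otimes v',\,v\wedge w]$ with $v,v',w\in\C^A$. Here we choose a base point whose orbit oscillates.

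For $y\in\R^{A-1}$ put
\[
\Lambda_t(y)=\big\{\big(e^{-(A-1)t}a,\ e^t(\mathbf b-ay)\big):\ (a,\mathbf b)\in\Z\times\Z^{A-1}\big\}.
\]
A \emph{system} is a family of $A$ continuous piecewise linear functions on $[t_0,\infty)$, with $t_0\geq0$, which vanish at $t_0$, have sum zero, and satisfy two conditions:
\begin{itemize}
\item on each interval of linearity, some of them, called \emph{active}, coincide, and the others have slope $1$;
\item the common value of the active functions never jumps down.
\end{itemize}
We use Roy's theorem \cite{Roy1}, in the form for generalized systems \cite[\S4]{Roy2} and transformed by Mahler duality: \emph{for every system there is $y$ such that the logarithms of the successive minima of $\Lambda_t(y)$ are the values of the system at $t$, in increasing order, up to $O(1)$.} Rational projective transformations only change the $O(1)$, so $y$ can be taken arbitrarily small.

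Call a nonzero vector $v=(v_1,\dots,v_A)$ \emph{axial} if $|v_1|\gg\|v\|$, with a fixed implied constant.

\begin{lemma}\label{axial}
Suppose that on $[t-T,t]$ the active functions are exactly the maximal ones, with $T$ large. If the gap between the $l$-th and $(l+1)$-th smallest values at time $t$ is large enough, then the span of the first $l$ minimal vectors of $\Lambda_t(y)$ contains no axial vector. Consequently, every axial vector of $\Lambda_t(y)$ has norm $\gg$ the last minimum.
\end{lemma}

\begin{proof}
The $l$ smallest functions are inactive on $[t-T,t]$, so the gap is large throughout. The span therefore comes from one fixed sublattice of $\Z^A$, whose covolume at time $t-T$ is $\asymp e^{-lT}$ times its covolume at time $t$. If the span contained an axial vector, the coordinates involving $e_1$ would carry a fixed proportion of its Pl\"ucker vector. The same ratio would then be $\gg e^{(A-l)T}$, a contradiction. Finally, a lattice vector much shorter than the last minimum lies in the span below a large gap.
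\end{proof}

\emph{Two systems.} Put $L_i=1.1^i$, $t_0=100$ and $l=\lceil0.9A\rceil$. The intervals $[100L_i,110L_i]$, $i\geq0$, tile $[t_0,\infty)$.

The first system is zero except for one excursion in each of these intervals. In it, $l$ functions are active and descend together until they reach $-0.8L_i$ at time $109L_i$. This takes less than $8L_i$. The other $A-l$ functions are then active until all return to zero at time $109.8L_i$.

In the second system the maximal functions are active, except during the intervals $[109.01L_i,109.11L_i]$. During each of these, a single function, maximal at the start, is the only active one.

Let $y_1,y_2$ be small vectors realizing the two systems. Take $y=(y_1,y_2)$ in \eqref{event}, and write $\Lambda_t=\Lambda_t(y_1)$ and $\Lambda'_t=\Lambda_t(y_2)$.

Let $t\in[100L_i,110L_i]$ with $i$ large, and let $D_1,D_2,\dots$ be the absolute values of the negative members of the second system at time $t$. Maximal functions are nonnegative, so negative values arise only from the single descents. Hence
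\begin{equation}\label{upper}
\max D_j\leq0.1AL_i,\qquad\sum D_j\leq1.1AL_i .
\end{equation}
For $i-20\leq i'<i$, the function that descended in the $i'$-th interval has since stayed below $110L_i-0.1AL_{i'}<0$, and so has remained inactive. Thus $\sum D_j\geq(0.85A-2200)L_i\geq0.82AL_i$. As the values add up to zero,
\begin{equation}\label{lower}
\text{the maximum of the second system at time $t$ is at least }0.82L_i .
\end{equation}

\emph{The estimate.} After changing the constants, it is enough to treat \eqref{event} at the times $At$ with $t\in\N$. Write $\bv$ as a tensor product whose first factor is primitive. Then \eqref{event} yields axial vectors $v\in\Lambda_t$ and $v'\in\Lambda'_t$, and a vector $w\in\Lambda_t$, with $v\wedge w=v'_1\,v\wedge e^{At}\omega'$. Here $W_1$ is identified with $e_1^\perp$. So
\begin{equation}\label{event2}
\|v\|\,\|v'\|\asymp1,\qquad v'_1e^{At}\omega\in w+\R v+O(\|v'\|).
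\end{equation}

Suppose first that $t\notin[109.01L_i,109.12L_i]$. Lemma~\ref{axial} and \eqref{lower} give $\|v'\|\gg e^{0.82L_i}$, while $\|v\|\gg e^{-0.8L_i}$. So \eqref{event2} has no solution for large $i$.

Now let $t\in[109.01L_i,109.12L_i]$, and let $\Pi$ be the span of the first $l$ minimal vectors of $\Lambda_t$. By Lemma~\ref{axial}, $v\notin\Pi$. The projection of $\Lambda_t$ along $\Pi$ has comparable successive minima and covolume $\asymp e^\Delta$, where
\[
\Delta\geq0.68\,lL_i\geq0.61AL_i .
\]
Fix an integer $a$ with $\|v\|\asymp e^a$, so that $0\leq a\leq\max D_j+O(1)$. There are $O(e^{(A-l)a-\Delta})$ choices for $v$ modulo $\Pi$, and $O\big(\exp\sum_j\max(0,D_j-a)\big)$ choices for $v'$.

For each choice, project \eqref{event2} along $\Pi+\R v$. The image of $\Lambda_t$ has rank $A-l-1$, covolume $\gg e^{\Delta-a}$ and covering radius $\ll e^t\leq|v'_1|e^{At}$. Since $v$ is axial, the restriction of the projection to $e_1^\perp$ has a bounded right inverse. So the admissible $\omega$ have measure $O(e^{-(A-l-1)a}e^{a-\Delta})$.

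The total for this $a$ is therefore
\[
\ll\exp\Big(2a+\sum_j\max(0,D_j-a)-2\Delta\Big).
\]
The first two terms add up to at most $\sum D_j$ if two of the $D_j$ exceed $a$, and to at most $2\max D_j+O(1)$ otherwise. By \eqref{upper}, summing over $a$ gives
\[
m_{At}\ll L_i\,e^{(1.1-1.22)AL_i}.
\]
Since $t\asymp L_i$, this is summable. The contradiction completes the proof of Theorem~\ref{every}.\qed

\section{Remaining questions}\label{sec:open}

\textbf{The exceptional pairs.}
We have not decided the pairs of $\mathcal E$, apart from those that also occur in the list of Theorem~\ref{every}. By Theorem~\ref{generic}, each of them carries a manifold on which almost every point is a Dirichlet point, so only a null set is at stake. We made no attempt to optimize the bounds $16$ and $10^5$. The smallest open case is $(7,11)$.

\bigskip

\noindent\textbf{The true exponent.}
For a pair outside the list of Theorem~\ref{generic}, what is the largest almost sure value of $\beta$ on a nondegenerate manifold? The proof of Lemma~\ref{simplex} gives an upper bound for each rational space of forms, but we do not know when the best of these bounds is attained.

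\bigskip

\noindent\textbf{Low regularity.}
Lemma~\ref{alg} uses derivatives of high order, whereas nondegeneracy may involve only the first two. We do not know whether manifolds of class $C^2$ realize further pairs.

\end{document}
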